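\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\chd}{chd}
\DeclareMathOperator{\Gcd}{Gcd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The center of an aspherical manifold group]{The center of the fundamental group of a closed aspherical manifold is finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

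\begin{abstract}
We prove that the fundamental group of a closed aspherical manifold, and more generally any group of type $FP$, has finitely generated center. The proof rests on a general theorem: a group of type $FP_\infty$ that is finite dimensional in a coarse sense has finite rational cohomological dimension. We also deduce that type $FP$ over $\Q$ is a quasi-isometry invariant, and that Talelli's conjecture on Gorenstein dimension holds for residually finite groups of type $FP_\infty$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{FW}, Farrell and Wu established the Farrell-Jones Conjecture for the groups $BS(1,d)=\Z[\frac1d]\rtimes\Z$. These groups have a finite classifying space, yet they contain the infinitely generated abelian group $\Z[\frac1d]$, which no CAT(0) group does. Mess \cite{Me} showed that infinitely generated abelian subgroups also occur in fundamental groups of closed aspherical manifolds. Whether such a subgroup can be \emph{central} is a question that goes back to the work of Conner and Raymond on torus actions; see \cite{CR}, \cite{LR}. It belongs to the same rigidity program. The Farrell-Jones Conjecture compares the homeomorphisms of an aspherical manifold with its self homotopy equivalences, and the fundamental group of the space of the latter is the center \cite{Go}. We answer the question.

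\begin{thm}\label{center}
Let $G$ be a group of type $FP_\infty$ with $\cd_\Q G<\infty$. Then the center of $G$ is finitely generated. In particular, this holds for the fundamental group of every finite aspherical complex and of every closed aspherical manifold.
\end{thm}

The conclusion was known for CAT(0) groups and for groups of type $FP$ of dimension at most two \cite{Bi}. Type $FP_\infty$ cannot be weakened to $FP_n$ for any fixed $n$, as the examples of Abels and Brown \cite{AB} show. The companion conjecture of Conner and Raymond, that the center comes from a torus action, is false \cite{CWY}.

Theorem \ref{center} follows from a result on cohomological dimension. Let $R$ be $\Z$ or $\Q$, and let $R^G$ be the $RG$-module of all functions $G\to R$. We write $\chd_RG$ for the flat dimension of $R^G$ over $RG$, and call it the \emph{coarse homological dimension}. It is close to the invariants studied by Margolis \cite{Ma}. It is bounded above by the asymptotic dimension, by the Gorenstein cohomological dimension, and by the cohomological dimension of any group in which $G$ embeds coarsely (Proposition \ref{examples}).

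\begin{thm}\label{main}
Let $n\geq0$.
\begin{itemize}
\item[(i)] If $G$ is of type $FP_{n+1}$ over $\Q$ and $\chd_\Q G\leq n$, then $\cd_\Q G\leq n$.
\item[(ii)] If $G$ is residually finite, of type $FP_{n+1}$ over $\Z$, and $\chd_\Z G\leq n$, then $G$ has a subgroup $H$ of finite index with $\cd_\Z H\leq n$.
\end{itemize}
\end{thm}

The point is that the cohomological dimension is not assumed to be finite. Gersten \cite{Ge} and Sauer \cite{Sa} proved that cohomological dimension is a quasi-isometry invariant among groups for which it is finite. Dranishnikov \cite{Dr} bounded it by the asymptotic dimension for groups of type $FP$. For groups of type $FP_\infty$ and rational coefficients, we remove the finiteness assumption from both results. Talelli conjectured that a group of finite Gorenstein dimension has a finite dimensional classifying space for proper actions; see \cite{Ta}, \cite{BDT}, and \cite{MiT} for the case of actions on homotopy spheres. To our knowledge, the earlier general results on this conjecture place the group in Kropholler's hierarchy \cite{Kr}. Section \ref{further} contains these applications.

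\begin{rem}
We do not know whether (ii) holds with $H=G$ for every torsion free $G$ satisfying the other two hypotheses. So Talelli's conjecture remains open in general, even for groups of type $FP_\infty$. We prove no new case of the Farrell-Jones Conjecture.
\end{rem}

Our strategy is to build thin covers, in the spirit of \cite{BLR} and \cite{FW}, with the flow space replaced by a space of paths in the Cayley graph. The paths of length $k$ span a $k$-dimensional complex. For large $k$ we find an invariant \emph{random} cover of it of dimension $k-1$. The reason is that the number of paths grows exponentially in $k$, whereas the probability that a random Voronoi cover has a point of multiplicity $k+1$ on a given simplex is at most $C^kk^{-k/2}$. It follows that cycles made of paths can be filled equivariantly (Proposition \ref{fill}). The hypotheses of Theorem \ref{main} show that the obstruction to $\cd G\leq n$ is carried by such cycles, in every degree $k$.

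Several ideas are borrowed. We understand that the vanishing of high degree cycles with short steps underlies the recent proof of the Bass trace conjecture \cite{OAI}, and we claim no priority for that principle. The form needed here is proved from scratch. Small volume is known to force small width; see \cite{Pa}, and \cite{BS} for a randomized equivariant version. Voronoi covers with random shifts appear in \cite{MPX}, and invariant forms of the Lov\'asz Local Lemma in \cite{Be}. The coresolution in Section \ref{proofs} is modeled on that of Cornick and Kropholler \cite{CK}. Lemma \ref{torsion} is due to Kropholler \cite{Kr}.

Throughout, $R$ is $\Z$ or $\Q$. Unmarked tensor products are taken over $R$ and carry the diagonal action. We pass between left and right modules by inversion. A group is of type $FP_n$ over $R$ if the trivial module $R$ has a projective resolution that is finitely generated in degrees $\leq n$. It is of type $FP$ if it is of type $FP_\infty$ and has finite cohomological dimension. When no ring is named, it is $\Z$. We use \cite{Br} and \cite{Bi} for standard homological algebra.

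\section{A model for chains with short steps}\label{model}

In this section we define the space of paths, and show that a thin cover of it gives a filling of cycles.

Let $G$ be generated by a finite symmetric set $S$ containing $1$, and put $\kappa=\max(|S|,2)$. Let $\dist$ be the left invariant word metric. The closed ball $B(x,r)$ has at most $\kappa^r$ elements. Fix an integer $k\geq1$.

Let $C_*$ be the standard free resolution of $R$. Thus $C_j=R[G^{j+1}]$, the boundary $\partial$ is the alternating sum of the omissions of a coordinate, and $\varepsilon\colon C_0\to R$ is the augmentation. A \textbf{path} is a tuple $\sigma=(x_0,\dots,x_k)$ with $x_{i-1}^{-1}x_i\in S$ for all $i$. Let $W_*\subseteq C_*$ be the subcomplex spanned by the paths and their faces. It is a complex of free $RG$-modules, and its top term $W_k$ is spanned by the paths.

Let $\mathcal P$ be the convex set of finitely supported probability measures on $G$, with the $\ell^1$-metric. For a path $\sigma$, let $|\sigma|\subseteq\mathcal P$ be the convex hull of $\delta_{x_0},\dots,\delta_{x_k}$, and put $U_\sigma=B(x_0,4k)$. The \textbf{space of paths} $X$ is the union of the sets $|\sigma|$. Put
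\[
c=\log(4\kappa^4),\qquad \Omega=[-ck,ck]^G .
\]
For a real function $\omega$ on $G$, a point $z\in G$ and $\mu\in X$, define
\[
F_\mu(z)=\sum_x\mu(x)\dist(x,z),\qquad Y^\omega_\mu(z)=\omega(z)+cF_\mu(z).
\]
Note that $Y^{g\omega}_{g\mu}(gz)=Y^\omega_\mu(z)$.

\begin{lem}\label{local}
If $\omega\in\Omega$, $\mu\in|\sigma|$ and $z\notin U_\sigma$, then $Y^\omega_\mu(z)\geq Y^\omega_\mu(x_0)+c$.
\end{lem}

\begin{proof}
The measure $\mu$ is supported in $B(x_0,k)$. Hence $F_\mu(x_0)\leq k$ and $F_\mu(z)\geq3k+1$. So $Y^\omega_\mu(x_0)\leq2ck$ and $Y^\omega_\mu(z)\geq2ck+c$.
\end{proof}

In particular, for $\omega\in\Omega$ and $\mu\in|\sigma|$, the function $Y^\omega_\mu$ attains its minimum, and all its minimizers lie in $U_\sigma$.

\begin{defn}
Let $0<\eta\leq1$ and $\omega\in\Omega$. The sets
\[
V_z=\{\mu\in X\mid Y^\omega_\mu(z)<\min Y^\omega_\mu+\eta\},\qquad z\in G,
\]
cover $X$. We call $\omega$ \textbf{$\eta$-thin} if every point of $X$ lies in at most $k$ of them.
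\end{defn}

\begin{lem}\label{chains}
Suppose that one of the following holds for some $\eta$.
\begin{itemize}
\item[(a)] $R=\Q$, $H=G$, and there is a $G$-invariant Borel probability measure on $\Omega$ for which almost every $\omega$ is $\eta$-thin.
\item[(b)] $R=\Z$, $H$ is a normal subgroup of $G$ with $H\cap B(1,8k)=\{1\}$, and there is an $H$-invariant $\eta$-thin function $\omega$.
\end{itemize}
Then there is an $RH$-linear map $h\colon W_k\to C_{k+1}$ with $\partial h(w)=w$ for every cycle $w\in W_k$.
\end{lem}

\begin{proof}
Let $O_*$ be the oriented chain complex of the Rips complex of scale $8k$. So $O_j$ is spanned by the products $x_0\wedge\dots\wedge x_j$ whose factors form a set of diameter at most $8k$. In case (a), $O_j$ is projective over $\Q G$, because stabilizers of simplices are finite. In case (b), an element $g\in H$ that preserves a simplex containing $x$ satisfies $x^{-1}gx\in H\cap B(1,8k)$. So $g=1$, and $O_j$ is free over $\Z H$. In both cases there is an $RH$-linear chain map $u\colon O_*\to C_*$ preserving augmentations.

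It suffices to construct an $RH$-linear chain map $f\colon W_*\to O_*$ that preserves augmentations and vanishes in degree $k$. Indeed, $uf$ is then $RH$-homotopic to the inclusion $W_*\to C_*$, and the degree $k$ part of the homotopy is the required $h$.

Barycentric subdivision of affine chains is a $G$-equivariant chain map $\mathrm{sd}$ of the complex $R[\mathcal P^{*+1}]$, which contains $W_*$. Choose $l$ so large that, for every path $\sigma$, the tuples occurring in $\mathrm{sd}^l\sigma$ have diameter less than $\eta/(10ck)$. All their entries lie in $|\sigma|$.

In case (a), let $v_\omega(\mu)\in\R[G]$ be the average of the minimizers of $Y^\omega_\mu$. In case (b), $H$ acts freely on $X$ by the argument above, so we can choose a single minimizer $v_\omega(\mu)\in G$, equivariantly under $H$. In both cases $\varepsilon(v_\omega(\mu))=1$. So, by Lemma \ref{local}, the formula
\[
(\mu_0,\dots,\mu_j)\longmapsto v_\omega(\mu_0)\wedge\dots\wedge v_\omega(\mu_j)
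\]
defines a chain map on tuples that lie in a common $|\sigma|$. Its values lie in $O_*\otimes\R$ in case (a), and in $O_*$ in case (b). Let $f_\omega$ be the composite of $\mathrm{sd}^l$ with this map.

We claim that $f_\omega$ vanishes in degree $k$ when $\omega$ is $\eta$-thin. Let $(\mu_0,\dots,\mu_k)$ occur in $\mathrm{sd}^l\sigma$. For $z\in U_\sigma$ we have
\[
|Y^\omega_{\mu_i}(z)-Y^\omega_{\mu_0}(z)|\leq5ck\,\|\mu_i-\mu_0\|_1<\eta/2 .
\]
Hence every minimizer $z$ of any $Y^\omega_{\mu_i}$ satisfies $\mu_0\in V_z$. There are at most $k$ such $z$. The $k+1$ vectors $v_\omega(\mu_i)$ therefore lie in the span of $k$ elements of $G$, and their exterior product is zero.

In case (b), take $f=f_\omega$. In case (a), each $f_\omega(\tau)$ lies in a finite dimensional space independent of $\omega$, and its coefficients are bounded Borel functions of $\omega$. Also $f_{g\omega}(g\tau)=gf_\omega(\tau)$. So the expectation of $f_\omega$ is an equivariant chain map $W_*\to O_*\otimes\R$ that vanishes in degree $k$. To obtain $f$, apply to its coefficients a $\Q$-linear map $\R\to\Q$ that sends $1$ to $1$.
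\end{proof}

\section{Thin covers of the space of paths}\label{covers}

In this section we show that a random function is very likely to be thin on any given simplex. We then use the Local Lemma to make it thin everywhere.

Let $\gamma$ be the probability measure on $\R$ with $\gamma((y,\infty))=\exp(-e^y)$. Its density is $e^y\exp(-e^y)$.

\begin{lem}\label{ties}
Let $\sigma$ be a path, and let the values $\omega(z)$, $z\in U_\sigma$, be independent with law $\gamma$. Let $E$ be the event that, for some $\mu\in|\sigma|$, the restriction of $Y^\omega_\mu$ to $U_\sigma$ has at least $k+1$ minimizers. Then
\[
\Pr(E)\leq\frac{(2c\sqrt k)^k}{(k+1)!}.
\]
\end{lem}

\begin{proof}
Parametrize $|\sigma|$ by the simplex $T=\{1\geq s_1\geq\dots\geq s_k\geq0\}$, of volume $1/k!$, through
\[
\mu_s=\delta_{x_0}+\sum_{j=1}^ks_j(\delta_{x_j}-\delta_{x_{j-1}}).
\]
Write $F_s=F_{\mu_s}$. Each $F_s(z)$ is affine in $s$. Since $\dist(x_{j-1},x_j)\leq1$, its partial derivatives have absolute value at most $1$.

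Fix distinct points $z_0,\dots,z_k\in U_\sigma$, and consider the affine map
\[
\Psi\colon T\times\R\to\R^{k+1},\qquad\Psi(s,y)=\bigl(y-cF_s(z_i)\bigr)_{i=0}^k.
\]
Let $J$ be the absolute value of its Jacobian. Subtracting the first row from the others shows that $J$ is $c^k$ times the absolute value of a $k\times k$ determinant with entries in $[-2,2]$. By Hadamard's inequality, $J\leq(2c\sqrt k)^k$.

The points $z_0,\dots,z_k$ are all minimizers at $\mu_s$, with minimum $y$, exactly when $(\omega(z_i))_i=\Psi(s,y)$ and $\omega(z)\geq y-cF_s(z)$ for the other $z\in U_\sigma$. If $J=0$, the probability that this happens for some $(s,y)$ is zero. Otherwise $\Psi$ is injective and we can change variables. Put
\[
Z_s=\sum_{z\in U_\sigma}e^{-cF_s(z)},\qquad\nu_s(z)=e^{-cF_s(z)}/Z_s .
\]
The probability equals
\[
J\int_T\int_\R e^{(k+1)y}\exp(-Z_se^y)\prod_{i=0}^ke^{-cF_s(z_i)}\,dy\,ds
=J\,k!\int_T\prod_{i=0}^k\nu_s(z_i)\,ds .
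\]
Since $\sum_z\nu_s(z)=1$, the sum of $\prod_i\nu_s(z_i)$ over all subsets $\{z_0,\dots,z_k\}$ is at most $1/(k+1)!$. Summing over these subsets gives the bound.
\end{proof}

Put
\[
p=\frac{4(2c\sqrt k)^k}{(k+1)!},\qquad D=\kappa^{9k}.
\]
For a given path $\sigma$, at most $D$ paths $\tau$, including $\sigma$, satisfy $U_\tau\cap U_\sigma\neq\emptyset$. Since $(k+1)!\geq(k/e)^k$, we have
\begin{equation}\label{slack}
epD\leq4e\Bigl(\frac{2ec\kappa^9}{\sqrt k}\Bigr)^k\leq1
\end{equation}
for all sufficiently large $k$.

Let $E_\sigma(\eta)$ be the event that, for some $\mu\in|\sigma|$, at least $k+1$ points $z\in U_\sigma$ satisfy $Y^\omega_\mu(z)<\min_{U_\sigma}Y^\omega_\mu+\eta$. It is an open condition on $\omega|_{U_\sigma}$. By Lemma \ref{local}, a function $\omega\in\Omega$ is $\eta$-thin if it lies in no $E_\sigma(\eta)$.

\begin{lem}\label{small}
Give $\Omega$ the product measure whose factors are $\gamma$ conditioned on $[-ck,ck]$. There is an $\eta\in(0,1]$ such that $\Pr(E_\sigma(\eta))\leq p$ for every path $\sigma$.
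\end{lem}

\begin{proof}
First use the unconditioned law. Since $|\sigma|$ is compact and $U_\sigma$ is finite, the events $E_\sigma(\eta)$ decrease to the event of Lemma \ref{ties} as $\eta\to0$. There are finitely many orbits of paths. So for some $\eta$ all these events have probability at most $p/2$.

The complement of $[-ck,ck]$ has $\gamma$-measure at most $2e^{-ck}$, and
\[
2e^{-ck}|U_\sigma|\leq2\cdot4^{-k}\leq\tfrac12 .
\]
So conditioning all the values on $U_\sigma$ multiplies probabilities by at most $2$.
\end{proof}

We need two forms of the Local Lemma. The proof is in the Appendix.

\begin{lem}\label{lll}
Assume \eqref{slack}, and let $\eta$ be as in Lemma \ref{small}.
\begin{itemize}
\item[(a)] There is a $G$-invariant Borel probability measure on $\Omega$ for which every $E_\sigma(\eta)$ is a null set.
\item[(b)] If $H$ is a normal subgroup of finite index with $H\cap B(1,8k)=\{1\}$, then some $H$-invariant $\omega\in\Omega$ lies in no $E_\sigma(\eta)$.
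\end{itemize}
\end{lem}

Lemmas \ref{chains} and \ref{lll} give the result of this section.

\begin{prop}\label{fill}
Let $k$ be sufficiently large in terms of $|S|$. If $R=\Q$, put $H=G$. If $R=\Z$, assume that $G$ is residually finite, and let $H$ be a normal subgroup of finite index with $H\cap B(1,8k)=\{1\}$. Then there is an $RH$-linear map $h\colon W_k\to C_{k+1}$ such that $\partial h(w)=w$ for every cycle $w\in W_k$. \qed
\end{prop}

\section{Quotient groups and their finite subgroups}\label{algebra}

In this section we collect the algebra needed to pass from Theorem \ref{main} to Theorem \ref{center}.

Write $A=R^G$, with the action $(ga)(x)=a(g^{-1}x)$. It is a commutative ring on which $G$ acts by automorphisms, and it is flat over $R$. An $R$-linear functional $\lambda$ on an $RG$-module $B$ gives an equivariant map
\begin{equation}\label{hat}
\hat\lambda\colon B\to A,\qquad\hat\lambda(b)(g)=\lambda(g^{-1}b).
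\end{equation}
If $b$ is fixed by $G$ and $\lambda(b)=1$, then $\hat\lambda(b)=1$. We will also use the following standard fact: the tensor product of a flat $RG$-module with an $R$-flat $RG$-module is flat over $RG$.

\begin{lem}\label{criterion}
Suppose that for every $RG$-module $V$ the map
\[
H_{n+1}(G;V)\to H_{n+1}(G;V\otimes A)
\]
induced by $v\mapsto v\otimes1$ is zero. Then $\chd_RG\leq n$.
\end{lem}

\begin{proof}
Apply the hypothesis to $V\otimes A$. Multiplication in $A$ gives an equivariant left inverse of $V\otimes A\to V\otimes A\otimes A$. Hence $\Tor^{RG}_{n+1}(V,A)=H_{n+1}(G;V\otimes A)=0$ for every $V$.
\end{proof}

\begin{lem}\label{complex}
Let $K_*$ be a complex of finitely generated projective $RG$-modules in degrees $\geq0$. Suppose that $H_0(K)$ is the trivial module $R$, and that every $H_j(K)$ is finitely generated over $R$.
\begin{itemize}
\item[(i)] The group $G$ is of type $FP_\infty$ over $R$.
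\item[(ii)] If $K_j=0$ for $j>n$, then $\chd_RG\leq n$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Every group is of type $FP_0$. Suppose that $G$ is of type $FP_j$. Then every $RG$-module $V$ that is finitely generated over $R$ is of type $FP_j$. If $V$ is $R$-free, this is seen by tensoring a free resolution of $R$ with $V$. If $V$ is a vector space over $\mathbb F_\ell$, the same construction gives a resolution by free $\mathbb F_\ell G$-modules, and $\mathbb F_\ell G$ is of type $FP$ over $\Z G$. In general $V$ is a finite extension of modules of these two kinds.

Therefore the truncation $\tau_{\geq1}K=\ker(K\to R)$ has a free resolution $P'$ in degrees $\geq1$ that is finitely generated in degrees $\leq j+1$. The mapping cone of $P'\to K$ is a projective resolution of $R$ that is finitely generated in degrees $\leq j+2$. The claim follows by induction.

(ii) Let $\mathcal E=\Hom_R(K,K)$, with the conjugation action. As a complex of $R$-modules, $K$ is homotopy equivalent to a bounded complex of finitely generated free modules. So the natural equivariant chain map
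\[
K\otimes\Hom_R(K,R)\longrightarrow\mathcal E
\]
is an $R$-linear homotopy equivalence. Its source is a bounded complex of flat $RG$-modules in degrees $\leq n$. Hence the hyperhomology group $H_{n+1}(G;V\otimes\mathcal E)$ vanishes for every $V$.

Let $\varepsilon\colon K_0\to R$ be the augmentation, and choose $v\in K_0$ with $\varepsilon(v)=1$. Then $\lambda(\varphi)=\varepsilon(\varphi(v))$, for $\varphi$ of degree zero, defines an $R$-linear chain map $\mathcal E\to R$ with $\lambda(\mathrm{id})=1$. By \eqref{hat}, the unit $R\to A$ factors through $\mathcal E$ by equivariant chain maps. Now apply Lemma \ref{criterion}.
\end{proof}

\begin{lem}[Kropholler \cite{Kr}]\label{torsion}
If $G$ is of type $FP_{n+1}$ over $\Z$ and $\cd_\Q G\leq n$, then the orders of the finite subgroups of $G$ are bounded.
\end{lem}

\begin{proof}
Let $P_*$ be a free resolution of $\Z$ that is finitely generated in degrees $\leq n+1$. Put $M=\operatorname{coker}(P_{n+1}\to P_n)$. This module is finitely generated and torsion free, and $P_n\to M$ splits after tensoring with $\Q$. Clearing denominators, we find an integer $m\geq1$ such that $m\cdot\mathrm{id}_M$ factors through $P_n$.

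Let $F$ be a finite subgroup. Then $m$ annihilates $\Ext^1_{\Z F}(M,V)=H^{n+1}(F;V)$ for every $V$. By dimension shifting, $V$ can be chosen so that this group is $\widehat H^0(F;\Z)=\Z/|F|$. So $|F|$ divides $m$.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

In this section we prove Theorem \ref{main}, and deduce Theorem \ref{center} from it.

\begin{proof}[Proof of Theorem \ref{main}]
Let $R=\Q$ in case (i) and $R=\Z$ in case (ii). Choose a free resolution $P_*$ of $R$ that is finitely generated in degrees $\leq n+1$, and put
\[
M=\operatorname{coker}(P_{n+1}\to P_n).
\]
This module is finitely presented and $R$-flat. Since $P_*\otimes A$ is a flat resolution of $A$ and $\chd_RG\leq n$, the module $M\otimes A$ is flat over $RG$. We will show that $M$ is flat over $RH$, where $H=G$ in case (i), and $H$ has finite index in case (ii). Being finitely presented, $M$ is then projective over $RH$, and this means that $\cd_RH\leq n$.

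\medskip
\textbf{Step 1. A partition of unity on $M\otimes A$.}
A map from a finitely presented module to a flat module factors through a finitely generated free module. So there are equivariant maps
\[
M\xrightarrow{\ \alpha\ }(RG)^r\xrightarrow{\ \beta\ }M\otimes A,\qquad\beta\alpha(m)=m\otimes1 .
\]
For $x\in G$, let $q_x$ be the $R$-linear projection of $(RG)^r=\bigoplus_{y\in G}yR^r$ onto $xR^r$. Define an $R$-linear endomorphism of $M\otimes A$ by
\[
\pi_x(m\otimes a)=\bigl(\beta q_x\alpha(m)\bigr)\cdot a,
\]
where the dot is multiplication in the factor $A$. Each element is killed by all but finitely many $\pi_x$, and
\begin{equation}\label{partition}
\sum_x\pi_x=\mathrm{id},\qquad g\pi_xg^{-1}=\pi_{gx}.
\end{equation}

Choose a finitely generated $R$-submodule $L\subseteq M$ with $\beta(R^r)\subseteq L\otimes A$. Then choose a finite set $S\subseteq G$ such that $q_y\alpha(L)=0$ for $y\notin S$. The group $G$ is finitely generated, since it is of type $FP_1$. So we may assume that $S$ is symmetric, contains $1$ and generates $G$. By construction,
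\begin{equation}\label{support}
\pi_x(M\otimes A)\subseteq xL\otimes A,\qquad\pi_y(xL\otimes A)=0\ \text{ if }x^{-1}y\notin S.
\end{equation}
Fix $k$, $H$ and $h$ as in Proposition \ref{fill} for this set $S$.

\medskip
\textbf{Step 2. A coresolution with short steps.}
Put $\bar A=A/R1$. The sequence $0\to R\to A\to\bar A\to0$ splits over $R$, so $\bar A$ is $R$-flat. Define
\[
E_j=M\otimes A\otimes\bar A^{\otimes j},\qquad M'=M\otimes\bar A^{\otimes(k+1)}.
\]
The modules $E_j$ are flat over $RG$, and $M'$ is flat over $R$. There is an exact sequence
\begin{equation}\label{cores}
0\to M\to E_0\xrightarrow{\delta}E_1\xrightarrow{\delta}\cdots\xrightarrow{\delta}E_k\xrightarrow{\rho}M'\to0,
\end{equation}
where
\[
\delta(m\otimes a\otimes b)=m\otimes1\otimes\bar a\otimes b,\qquad\rho(m\otimes a\otimes b)=m\otimes\bar a\otimes b.
\]
Let $\pi_x$ act on $E_j$ through the first two factors. The relations \eqref{partition} still hold. Since $\delta$ does not change the factor $M$, \eqref{support} gives
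\begin{equation}\label{short}
\pi_y\,\delta\,\pi_x=0\quad\text{if }x^{-1}y\notin S .
\end{equation}
Note that $S$ does not depend on $j$.

\medskip
\textbf{Step 3. Comparison with the standard resolution.}
For $0\leq j\leq k$, define $\theta_j\colon E_j\to C_{k-j}\otimes M'$ by
\[
\theta_j(v)=\sum_{x_j,\dots,x_k\in G}(x_j,\dots,x_k)\otimes\rho\,\pi_{x_k}\delta\,\pi_{x_{k-1}}\cdots\delta\,\pi_{x_j}(v).
\]
The sum is finite, and $\theta_j$ is equivariant by \eqref{partition}. Let $j<k$ and apply $\partial\otimes1$. The face omitting $x_j$ contributes $\theta_{j+1}(\delta v)$. A face omitting $x_i$ with $j<i<k$ contributes zero, since $\delta\delta=0$. The face omitting $x_k$ contributes zero, since $\rho\delta=0$. Thus
\[
(\partial\otimes1)\theta_j=\theta_{j+1}\delta,\qquad(\varepsilon\otimes1)\theta_k=\rho .
\]
Let $Z_k\subseteq C_k$ be the module of cycles. We have obtained a map from \eqref{cores} to the exact sequence
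\begin{equation}\label{bar}
0\to Z_k\otimes M'\to C_k\otimes M'\to\cdots\to C_0\otimes M'\to M'\to0 .
\end{equation}
It is the identity on $M'$, and on the left it is a map $\zeta\colon M\to Z_k\otimes M'$.

Let $V$ be any $RH$-module. The $k+1$ middle terms of both \eqref{cores} and \eqref{bar} are flat over $RH$. So the iterated connecting maps from $\Tor^{RH}_{k+2}(V,M')$ to $\Tor_1^{RH}(V,M)$ and to $\Tor_1^{RH}(V,Z_k\otimes M')$ are isomorphisms. By naturality,
\[
\zeta_*\colon\Tor^{RH}_1(V,M)\to\Tor^{RH}_1(V,Z_k\otimes M')
\]
is an isomorphism.

\medskip
\textbf{Step 4. Filling.}
By \eqref{short}, only paths occur in the sum defining $\theta_0$. Since $M'$ is $R$-flat, the image of $\zeta$ therefore lies in $(W_k\cap Z_k)\otimes M'$. Proposition \ref{fill} gives
\[
\zeta=(\partial\otimes1)(h\otimes1)\zeta .
\]
So $\zeta$ factors, as a map of $RH$-modules, through the flat module $C_{k+1}\otimes M'$. Hence $\zeta_*=0$. Together with Step 3, this shows that $\Tor_1^{RH}(V,M)=0$ for every $V$. So $M$ is flat over $RH$.
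\end{proof}

\begin{cor}\label{quotient}
Let $G$ be of type $FP_\infty$ with $\cd_\Q G\leq n$. Let $N$ be a normal subgroup such that every $H_j(N;\Z)$ is finitely generated. Then $G/N$ is of type $FP_\infty$, it satisfies $\cd_\Q(G/N)\leq n$, and the orders of its finite subgroups are bounded.
\end{cor}

\begin{proof}
Let $P_*$ be a resolution of $\Z$ by finitely generated free $\Z G$-modules. The complex $\Z\otimes_{\Z N}P_*$ of $\Z[G/N]$-modules has homology $H_*(N;\Z)$. By Lemma \ref{complex}(i), $G/N$ is of type $FP_\infty$. Over $\Q$ we can use instead a resolution of length $n$ by finitely generated projective modules. Then Lemma \ref{complex}(ii) gives $\chd_\Q(G/N)\leq n$. Now apply Theorem \ref{main}(i) and Lemma \ref{torsion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{center}]
Let $Z(G)$ be the center. Since $\cd_\Q\Z^r=r$, the ranks of the free abelian subgroups of $G$ are bounded. Choose $N\cong\Z^r$ of maximal rank in $Z(G)$. Then $N$ is normal in $G$, and $Z(G)/N$ is an abelian torsion subgroup of $G/N$. It is the directed union of its finite subgroups, whose orders are bounded by Corollary \ref{quotient}. So $Z(G)/N$ is finite, and $Z(G)$ is finitely generated.

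A closed manifold has the homotopy type of a finite complex. The fundamental group of a finite aspherical complex is of type $FP$. This gives the last assertion.
\end{proof}

\section{Further results}\label{further}

In this section we apply Theorem \ref{main} to coarse geometry, to Gorenstein dimension and to covering spaces. We write $\Gcd_RG$ for the Gorenstein projective dimension of the trivial $RG$-module $R$. We need only two facts about it; see \cite{BDT} and \cite{ET}. First, $\Gcd_RG\leq\cd_RG$. Second, if $\Gcd_RG\leq n$, then there is an $R$-split embedding of $R$ in an $R$-free $RG$-module of projective dimension at most $n$.

\begin{prop}\label{examples}
Let $G$ be finitely generated. Each of the following implies $\chd_RG\leq n$.
\begin{itemize}
\item[(a)] $\Gcd_RG\leq n$.
\item[(b)] $G$ has asymptotic dimension at most $n$.
\item[(c)] $G$ embeds coarsely in a countable group $G'$ with $\cd_RG'\leq n$.
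\end{itemize}
\end{prop}

\begin{proof}
In case (a), let $B$ be the module described above. By \eqref{hat}, the unit $R\to A$ factors through $B$. Since $H_{n+1}(G;V\otimes B)=0$ for every $V$, Lemma \ref{criterion} applies.

For the other cases, let $C^r_*\subseteq C_*$ be spanned by the tuples of diameter at most $r$. For each $r$ we construct an $R$-linear chain map $f\colon C^r_*\to C_*$ with three properties. It preserves augmentations, it vanishes in degree $n+1$, and in degrees $\leq n+1$ the chain $f(\tau)$ is supported within a bounded distance of $\tau$.

In case (b), partition $G$ into uniformly bounded sets so that each ball of radius $r$ meets at most $n+1$ of them. Send each point to a chosen representative of its set. Follow this by the chain map that kills tuples with a repeated entry and sorts the others, with sign, according to a fixed total order on $G$.

In case (c), let $\varphi\colon G\to G'$ be the coarse embedding. Choose $\psi\colon G'\to G$ so that $\varphi\psi(y)$ is a point of $\varphi(G)$ nearest to $y$. There is an equivariant chain endomorphism $u$ of the standard resolution of $G'$ that preserves augmentations and factors through a projective resolution of length $n$. In each degree there are finitely many orbits of tuples of a given diameter, so $u$ moves such tuples a bounded distance. Take $f=\psi_*u\,\varphi_*$.

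Given $f$, define $\tilde f\colon C^r_j\to C_j\otimes A$ for $j\leq n+1$ by requiring that the value of $\tilde f(\tau)$ at $g\in G$ be $gf(g^{-1}\tau)$. This lies in $C_j\otimes A$ by the bound on supports. The map $\tilde f$ is equivariant, commutes with boundaries, lifts the unit $R\to A$, and vanishes in degree $n+1$. Since $C_*\otimes A$ is a resolution of $A$, it is equivariantly homotopic to $\tau\mapsto\tau\otimes1$ in degrees $\leq n+1$. Every class in $H_{n+1}(G;V)$ is carried by some $C^r_*$. So Lemma \ref{criterion} applies again.
\end{proof}

\begin{cor}\label{coarse}
Let $G$ be of type $FP_\infty$ over $\Q$. Then $\cd_\Q G=\Gcd_\Q G$. Moreover, $\cd_\Q G$ is at most the asymptotic dimension of $G$, and at most $\cd_\Q G'$ for every countable group $G'$ in which $G$ embeds coarsely. If one of these numbers is finite and $G$ is of type $FP_\infty$ over $\Z$, then $G$ has finitely generated center and the orders of its finite subgroups are bounded.
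\end{cor}

\begin{proof}
Combine Proposition \ref{examples} with Theorem \ref{main}(i), Theorem \ref{center} and Lemma \ref{torsion}.
\end{proof}

\begin{cor}
Let $G$ and $G'$ be quasi-isometric finitely generated groups.
\begin{itemize}
\item[(i)] If $G'$ is of type $FP$ over $\Q$, then so is $G$, and $\cd_\Q G=\cd_\Q G'$.
\item[(ii)] If $G'$ is of type $FP$, then the orders of the finite subgroups of $G$ are bounded. If in addition $G$ is residually finite, then it is virtually of type $FP$.
\end{itemize}
\end{cor}

\begin{proof}
Type $FP_\infty$ over $R$ is a quasi-isometry invariant \cite{Al}, \cite{DK}. For (i), apply Corollary \ref{coarse} in both directions. For (ii), use that corollary, Proposition \ref{examples}(c) and Theorem \ref{main}(ii).
\end{proof}

\begin{cor}
A residually finite group $G$ of type $FP_\infty$ with $\Gcd_\Z G<\infty$ has finite virtual cohomological dimension. Hence it has a finite dimensional classifying space for proper actions.
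\end{cor}

\begin{proof}
The first statement follows from Proposition \ref{examples}(a) and Theorem \ref{main}(ii). The second is Serre's theorem \cite[Chapter VIII]{Br}.
\end{proof}

The next result applies, for example, to free, proper and cocompact actions on $S^a\times\R^b$. Recall that $\Gamma$ is a Poincar\'e duality group of dimension $m$ over $\Q$ if and only if it is of type $FP$ over $\Q$ and $H^*(\Gamma;\Q\Gamma)$ is one dimensional and concentrated in degree $m$ \cite{Bi}.

\begin{cor}\label{deck}
Let $Y\to Y_0$ be a connected regular covering with group $\Gamma$, where $Y_0$ is homotopy equivalent to a finite complex. Suppose that $H_*(Y;\Q)$ is finite dimensional, with top degree $t$.
\begin{itemize}
\item[(i)] The group $\Gamma$ is of type $FP$ over $\Q$.
\item[(ii)] If $H_*(Y;\Z)$ is finitely generated, then the orders of the finite subgroups of $\Gamma$ are bounded. If in addition $\Gamma$ is residually finite, then it is virtually of type $FP$.
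\item[(iii)] If $Y_0$ is a closed $n$-manifold and $Y$ is orientable, then $\Gamma$ is a Poincar\'e duality group of dimension $n-t$ over $\Q$.
\end{itemize}
\end{cor}

\begin{proof}
For (i) and (ii), replace $Y_0$ by a finite complex and apply Lemma \ref{complex} to the cellular chains of $Y$. Then use Theorem \ref{main} and Lemma \ref{torsion}.

For (iii), consider the spectral sequence
\[
E_2^{ij}=\Ext^i_{\Q\Gamma}(H_j(Y;\Q),\Q\Gamma)\ \Longrightarrow\ H^{i+j}(Y_0;\Q\Gamma)\cong H_{n-i-j}(Y;\Q).
\]
As a vector space, $E_2^{ij}\cong H^i(\Gamma;\Q\Gamma)\otimes H^j(Y;\Q)$. By (i), $H^*(\Gamma;\Q\Gamma)$ is nonzero and bounded. Let $a\leq b$ be its lowest and highest nonzero degrees. The corner terms $E_2^{a0}$ and $E_2^{bt}$ survive, and they give the lowest and highest nonzero groups of the abutment. Hence $a=n-t$, $b+t=n$, and $E_2^{bt}\cong H_0(Y;\Q)$. So $a=b=n-t$, and $H^b(\Gamma;\Q\Gamma)$ is one dimensional.
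\end{proof}

\begin{cor}
Let $G$ be the fundamental group of a closed aspherical $n$-manifold. Then $Z(G)\cong\Z^r$ for some $r$, and the identity component of the space of self homotopy equivalences of the manifold is weakly equivalent to the torus $T^r$. The quotient $G/Z(G)$ is a Poincar\'e duality group of dimension $n-r$ over $\Q$, and the orders of its finite subgroups are bounded.
\end{cor}

\begin{proof}
Since $G$ is torsion free, the first sentence follows from Theorem \ref{center} and \cite{Go}. A central element acts in the same way on $\Z G$ from the left and from the right, so it acts trivially on $H^n(G;\Z G)$. Therefore the covering space corresponding to $Z(G)$ is orientable. It is homotopy equivalent to $T^r$, so Corollary \ref{deck} applies.
\end{proof}

\begin{rem}
In $BS(1,d)$ with $d>1$, each nontrivial element of $\Z[\frac1d]$ has roots of unbounded order, and its centralizer is not finitely generated. Some such failure of finiteness is unavoidable. Suppose that $\cd_\Z G<\infty$ and that the centralizer $C$ of an element $g\neq1$ is of type $FP$. An $m$-th root of $g$ has order $m$ in $C/\langle g\rangle$. By Corollary \ref{quotient}, $m$ is bounded.
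\end{rem}

\appendix
\section*{Appendix}

We prove Lemma \ref{lll}, using the following theorem of Moser and Tardos \cite[Theorem 1.2]{MT}.

Consider finitely many events, each determined by a subset of a finite family of independent random variables. Suppose that each event has probability at most $p$ and shares variables with at most $D$ events, itself included, where $D\geq2$ and $epD\leq1$. Sample all the variables. As long as some event holds, choose one that holds, by any rule, and resample its variables. Then this procedure stops almost surely, and the expected number of times that any given event is resampled is at most $1$. (In the notation of \cite{MT}, take $x\equiv1/D$.)

Write $E_\sigma=E_\sigma(\eta)$.

\smallskip
(b) Take one variable for each coset of $H$, with the law of Lemma \ref{small}, and one event for each $H$-orbit of paths. Each $U_\sigma$ has diameter at most $8k$, so it injects into the set of cosets. Hence each event still has probability at most $p$, and it shares variables with at most $D$ events. The theorem gives an outcome in which no event holds. This is the required function.

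\smallskip
(a) Let $\omega_0$ have the product law of Lemma \ref{small}. Given $\omega_i$, call a path $\sigma$ \emph{active} if $\omega_i\in E_\sigma$. Give all paths fresh independent labels, uniform in $[0,1]$. \emph{Select} an active path $\sigma$ if its label is smaller than that of every other active path $\tau$ with $U_\tau\cap U_\sigma\neq\emptyset$. The sets $U_\sigma$ of the selected paths are disjoint. Resample the values on all of them, and call the result $\omega_{i+1}$. The law of every $\omega_i$ is $G$-invariant.

Fix $\sigma$ and $t$. What happens to $\sigma$ in the first $t$ rounds depends only on the paths within a bounded distance of it. So it is unchanged if we run the process with a sufficiently large finite family of events. For a finite family, treating the selected paths of each round one after another is an instance of the procedure of Moser and Tardos. Hence the expected number of rounds $i<t$ in which $\sigma$ is selected is at most $1$.

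Conditionally on $\omega_i$, an active path is selected with probability at least $1/D$. Letting $t\to\infty$, we obtain
\[
\sum_{i\geq0}\Pr(\omega_i\in E_\sigma)\leq D .
\]
In particular, $\Pr(\omega_i\in E_\sigma)\to0$. Since $\Omega$ is compact and metrizable, a subsequence of the laws of the $\omega_i$ converges weakly. The limit is $G$-invariant. It gives measure zero to every $E_\sigma$, because these sets are open. \qed

\end{document}
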